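\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Def}{Def}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{Irrationality of moduli spaces of principal bundles for the groups $G_2$, $F_4$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be one of the groups $G_2$, $F_4$, $E_8$, and let $D$ be a very general complex curve of sufficiently large genus. Then the moduli space of semistable principal $G$-bundles on $D$ is not retract rational. In particular it is neither rational nor stably rational, although it is unirational and a dense open subset of it carries a Poincar\'e family.
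\end{abstract}

\section{Introduction}

Notation and the standard results that we quote are collected in section \ref{terms}.

Let $G$ be a simply connected simple group and $D$ a smooth projective complex curve of genus at least two. The moduli space $M_G(D)$ of semistable $G$-bundles is unirational \cite{KNR}, and one would like to know whether it is rational. King and Schofield \cite{KS} proved rationality for vector bundles of fixed determinant and coprime rank and degree. Biswas and Hoffmann \cite{BH1} did the same for twisted symplectic bundles of odd degree. In both theorems the hypothesis amounts to the existence of a Poincar\'e family on a dense open set.

The obstruction to such a family comes from the centre of $G$ \cite{BH2}. The natural next cases are therefore the three simply connected simple groups with trivial centre, $G_2$, $F_4$ and $E_8$. For these the smooth locus of $M_G(D)$ has trivial Brauer group in genus at least three \cite{BHo}, and to our knowledge rationality has not been decided for any curve of genus at least two. We shall prove that for a very general curve of large genus these three moduli spaces are not even retract rational.

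We work over a $p$-adic field, with $p=2,3,5$ for $G_2,F_4,E_8$ respectively. The Rost invariant of a family of bundles gives a differential form modulo $p$, from which we extract a derivation in characteristic $p$. We find a family for which the eigenvalues of this derivation cannot vary along a rational curve in the moduli space.

Section \ref{rigidity} contains the algebra behind this rigidity. In section \ref{curve} we construct an auxiliary curve whose Jacobian has a one-dimensional formal group of large height as a quotient of its formal group. Section \ref{spectrum} defines the eigenvalues, and section \ref{moduli} glues copies of a suitable bundle together and completes the proof.

Several of the ideas have a history. Differential forms in characteristic $p$ were used to obstruct rationality by Koll\'ar \cite{Ko1} and Totaro \cite{To}; see also \cite{A1} for obstructions to $R$-triviality. Following a rational curve through its reductions is the method of specialising $R$-equivalence \cite{Ko2}. Detecting classes modulo $p$ by logarithmic forms at a $p$-adic place goes back to Bloch and Kato \cite{BK} and Bloch and Esnault \cite{BE}. Playing derivations against high powers of Frobenius is familiar from diophantine geometry over function fields, as in \cite{Vol}.

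The proof makes an extremal choice, and so gives no explicit bound on the genus. It also leaves open whether these moduli spaces admit a decomposition of the diagonal.

\section{Terminology}
\label{terms}

A variety is \emph{retract rational} if the identity of some dense open subset $M^\circ$ factors through an open subset of an affine space. Any two points of $M^\circ$ over an extension field $K$ are then the values at $0$ and $\infty$ of a rational map $\mathbb P^1_K\dashrightarrow M^\circ$. Stably rational varieties are retract rational. The property passes to direct factors, and it is unaffected by extensions of algebraically closed ground fields.

Throughout, $(G,p)$ is $(G_2,2)$, $(F_4,3)$ or $(E_8,5)$, and bundles live in characteristic zero, over fields containing an algebraically closed ground field $\Lambda$. The stack $\Bun_G$ is smooth over the base of any family of nodal curves. For a smooth curve $D$ of genus at least two it is irreducible. Since $G$ has trivial centre, it shares a dense open subvariety with $M_G(D)$.

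We identify $H^i(K,\mathbb Z/p)$ with $K^M_i(K)/p$ \cite{Voe}. We write $r(E)\in H^3(K,\mathbb Z/p)$ for the $p$-primary part of the Rost invariant of a torsor $E$ \cite{GMS}. The group $G$ contains a non-toral subgroup $V=\mu_p^3$, and $[a_1,a_2,a_3]$ denotes the $G$-torsor induced by the $V$-torsor with Kummer classes $a_i$. We use the following facts.
\begin{enumerate}
\item[(G1)] The centraliser of $V$ is finite, and the connected centraliser of any subgroup of order $p^2$ in $V$ is a maximal torus containing that subgroup \cite{Al}.
\item[(G2)] If the absolute Galois group of $K$ is a pro-$p$ group, every $G$-torsor over $K$ has the form $[a_1,a_2,a_3]$. With a suitable normalisation, $r([a_1,a_2,a_3])=\{a_1,a_2,a_3\}$ \cite{GMS,Ga}.
\end{enumerate}

Here is a consequence of (G1). The first factor of $V$ acts on the torus centralising the other two. The cocharacter lattice is thereby a free $\mathbb Z[\zeta_p]$-module of rank two, and the fixed points on the torus are those two factors. Choose a summand of rank one whose fixed group is the third factor. Its twist by $a_1$ is the norm one torus of $K(a_1^{1/p})/K$. A torsor under this torus over a $K$-variety, with generic class $f$ modulo norms, thus gives a $G$-bundle with generic fibre $[a_1,a_2,a_3f^e]$, for a fixed $e$ prime to $p$. In particular:
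\begin{enumerate}
\item[(G3)] The torsor $[a_1,a_2,a_3]$ is unchanged when $a_j$ is multiplied by a norm from $K(a_i^{1/p})$, where $i\ne j$.
\end{enumerate}

Let $D$ be a smooth projective curve over $\Lambda$ and $E$ a bundle on $D_K$. The Rost invariant of the generic fibre of $E$ is unramified, so it comes from $H^3(D_K,\mathbb Z/p)$ \cite{BO}. The K\"unneth formula gives
\begin{equation}
\label{kunneth}
r(E_{K(D)})=A+\sum_\eta B_\eta\cdot\{f_\eta\},\qquad A\in K_3^M(K)/p,\quad B_\eta\in K_2^M(K)/p .
\end{equation}
Here $\eta$ runs through a basis of $\Pic(D)[p]$ and $f_\eta\in\Lambda(D)^*$ represents $\eta$. Specialising at a general point $x\in D(\Lambda)$ shows that $A=r(E_x)$.

Now let $k$ be algebraically closed of characteristic $p$. By a \emph{standard field} $\kappa$ we mean the separable closure of some $k(u_1,\dots,u_s)$. The Cartier operator $\Car$ on closed forms is $p^{-1}$-linear and fixes logarithmic forms. A \emph{symbol form} is a non-zero form
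\[
\alpha=\dlog a_1\wedge\dlog a_2\wedge\dlog a_3 .
\]
It defines the subfield
\[
\kappa_\alpha=\{f\in\kappa: df\wedge\alpha=0\}=\kappa^p(a_1,a_2,a_3)
\]
and the $p^{-1}$-linear map $\lambda_\alpha\colon\kappa_\alpha\to\kappa$ given by $\Car(f\alpha)=\lambda_\alpha(f)\alpha$. Thus $\lambda_\alpha(\sum a^If_I^p)=f_0$, where $I$ runs through $\{0,\dots,p-1\}^3$.

A closed $2$-form $\beta$ in the span of the $da_i\wedge da_j$ defines a $\kappa^p$-linear derivation $\theta$ of $\kappa_\alpha$ by $df\wedge\beta=\theta(f)\alpha$. The field $\kappa_\alpha$ has dimension $p^3$ over the separably closed field $\kappa^p$, so $\theta^{p^3}$ is diagonalisable. Its set of eigenvalues is the \emph{spectrum} of $(\alpha,\beta)$.

Let $X$ be a smooth projective curve over $k$ with Jacobian $J_0$. A point $\eta$ of $J_0[p]$ over a $k$-algebra is a line bundle with trivialised $p$th power. The $p$th powers of local generators give local units $f$, and the forms $\dlog f$ glue to a regular relative differential. Pairing it with $\xi\in H^1(X,\cO)$ defines a homomorphism $\phi_\xi\colon J_0[p]\to\mathbb G_a$. By Cartier duality and the autoduality of $J_0$ \cite{Mu}, the map $\xi\mapsto\phi_\xi$ is an isomorphism
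\[
H^1(X,\cO)\cong\Hom(J_0[p],\mathbb G_a).
\]
If $\Phi$ is Frobenius on $H^1(X,\cO)$, then $\langle\omega,\Phi\xi\rangle=\langle\Car\omega,\xi\rangle^p$ and $\phi_{\Phi\xi}=\phi_\xi^p$.

\section{Rigidity in characteristic $p$}
\label{rigidity}

We say that $z_1,\dots,z_m\in\kappa_\alpha$ \emph{determine} $\alpha$ if two conditions hold:
\begin{itemize}
\item the elements $1,z_1,\dots,z_m$ span $\kappa_\alpha$ over $\kappa^p$;
\item the $p^{-1}$-linear maps $\kappa_\alpha\to\kappa$ which send all these elements into $\kappa_\alpha$ are precisely the $\kappa_\alpha$-multiples of $\lambda_\alpha$.
\end{itemize}
We first show how to obtain such a system from a single element.

Let $\Omega$ be the separable closure of $k(a_1,a_2,a_3,u_1,u_2,\dots)$, with infinitely many $u_i$. Let $\alpha=\dlog a_1\wedge\dlog a_2\wedge\dlog a_3$. Let $\Gamma$ be the group generated by all extensions to $\Omega$ of the following substitutions:
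\begin{enumerate}
\item permutations of the $u_i$;
\item scalings of the $a_i$ by elements of $k^*$;
\item $a_j\mapsto a_ia_j$ for $i\neq j$;
\item $a_3\mapsto a_3(1-u_1^pa_1)$.
\end{enumerate}
The group $\Gamma$ preserves $\alpha$, and so it preserves $\Omega_\alpha$ and commutes with $\lambda_\alpha$.

\begin{lemma}
\label{determine}
Let $z\in\Omega_\alpha\setminus\Omega^p$ satisfy $\lambda_\alpha(z)\in\Omega_\alpha$. Then there are $\gamma_1,\dots,\gamma_m\in\Gamma$, with $m\le 2p^3$, such that the $\gamma_iz$ determine $\alpha$.
\end{lemma}

\begin{proof}
Consider a $\Gamma$-stable $\Omega^p$-subspace of $\Omega_\alpha$, and take its reduced echelon basis with respect to the monomials $a^I$. By the substitutions of type 1, the coefficients lie in $k(a_1^p,a_2^p,a_3^p)$. By those of type 2, the basis consists of monomials. Those of type 3 permute the lines $\Omega^pa^I$ with $I\neq0$ transitively. So the subspace is $0$, $\Omega^p$, $\ker\lambda_\alpha$ or $\Omega_\alpha$. In particular $Z=\{1\}\cup\Gamma z$ spans $\Omega_\alpha$.

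Let $M$ be the $\Omega_\alpha$-space of $p^{-1}$-linear maps $\Omega_\alpha\to\Omega$ sending $Z$ into $\Omega_\alpha$. It contains $\lambda_\alpha$ and is stable under conjugation by $\Gamma$. Evaluation on a basis chosen from $Z$ shows that $\dim M\le p^3$. The common kernel of $M$ is $\ker\lambda_\alpha$ or $0$. In the first case $M=\Omega_\alpha\lambda_\alpha$.

In the second case $M$ has a basis $(\mu_i)$ for which $P=(\mu_i(a^I))$ is an invertible square matrix. Modulo the span of the $da_i$, the matrix $P^{-1}dP$ does not depend on the basis. It is therefore invariant under the substitutions of type 1. A finite sum $\sum g_i\,du_i$ with this invariance is zero, so $P$ has entries in $\Omega_\alpha$. It follows that $M$ consists of all maps sending every $a^I$ into $\Omega_\alpha$. One such map is $\mu(\sum a^If_I^p)=f_{(1,0,1)}$. For $\gamma$ of type 4, however,
\[
(\gamma^{-1}\mu\gamma)(a_3)=-u_1\notin\Omega_\alpha .
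\]
So the second case does not occur.

Finally, choose a basis of $\Omega_\alpha$ in $Z$ containing $1$. Fewer than $p^3$ further elements of $Z$ suffice to cut out $M$.
\end{proof}

Let $\kappa$ be standard, with coordinates $u_j$, and write forms over $\kappa(t)$ in terms of the $du_j$ and $dt/t$. We say that such a form \emph{specialises} at $t=0$ to a form over $\kappa$ if its coefficients are regular there and take the corresponding values. In particular, the coefficients of the terms containing $dt/t$ must vanish there. The same language applies at $t=\infty$. Symbol forms and spectra over $\kappa(t)$ are understood after passing to the separable closure.

\begin{lemma}
\label{specialise}
Let $(\alpha,\beta)$ be a pair of forms over $\kappa(t)$ as in the definition of the spectrum. Suppose that it specialises at $t=0$ to $(\alpha_0,\beta_0)$, where $\alpha_0$ is a symbol form. Then the characteristic polynomial of $\theta^{p^3}$ is regular at $t=0$ and specialises to that of $\theta_0^{p^3}$. The same holds at $t=\infty$.
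\end{lemma}

\begin{proof}
Take coordinates $a_1,a_2,a_3,v_1,\dots,v_s$ of $\kappa$ with $\alpha_0=\bigwedge\dlog a_i$, and put $v_0=t$. The kernel of $\alpha$ has a basis
\[
D_j=\partial_{v_j}+\sum_i g_{ij}\partial_{a_i},
\]
with the $g_{ij}$ regular at $0$ and $g_{ij}(0)=0$ for $j\ne0$. This kernel is closed under brackets and $p$th powers. Hence the $D_j$ commute and $D_j^p=0$.

The product of the operators $\sum_{l<p}(-v_j)^lD_j^l/l!$ therefore sends $a_i$ to an element $w_i$ killed by every $D_j$, and $w_i(0)=a_i$. The $w^I$ form a basis of $\kappa(t)_\alpha$ over $\kappa(t)^p$. Since their values at $0$ are independent over $\kappa^p$, a regular element has regular coordinates in this basis. The formula $df\wedge\beta=\theta(f)\alpha$ now shows that the matrix of $\theta$ is regular and specialises to the matrix of $\theta_0$. For $t=\infty$, replace $t$ by $1/t$.
\end{proof}

Let $n\ge7$ and $N=p^{n-6}$. Call $\epsilon$ \emph{special} for $\alpha$ if
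\[
\epsilon,\ \lambda_\alpha\epsilon,\ \dots,\ \lambda_\alpha^5\epsilon\in\kappa_\alpha
\qquad\text{and}\qquad
\lambda_\alpha^6\epsilon=\epsilon^N .
\]
A special element outside $k$ can be written $\epsilon=z^{p^j}$ with $z\notin\kappa^p$, and we call $j$ its \emph{level}. Since $\lambda_\alpha(f^p)=f$, a level $j\ge6$ would make $z$ algebraic over $\mathbb F_p$. So $j\le5$, and both $z$ and $\lambda_\alpha z$ lie in $\kappa_\alpha$.

\begin{theorem}
\label{rigid}
There is an $n$, depending only on $p$, with the following properties. Let $\alpha_0$ be a symbol form over a standard field $\kappa$.
\begin{enumerate}
\item Let $\alpha$ be a symbol form over $\kappa(t)$ specialising to $\alpha_0$ at $t=0$. Let $m\le2p^3$ and $j\le 5$. Let $z_1,\dots,z_m\in\kappa[[t]]$ have degree at most $p^3$ over $\kappa(t)$. If the $z_i^{p^j}$ are special for $\alpha$ and the $z_i(0)$ determine $\alpha_0$, then $\alpha=\alpha_0$.
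\item An element which is separable of degree at most $p^3$ over $\kappa(t)$, and special for $\alpha_0$, lies in $\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $z_0=1$, $L=\kappa(t)(z_1,\dots,z_m)$ and $L'=\{f\in L:df\wedge\alpha=0\}$. The extension $L/\kappa(t)$ is separable, of degree bounded in terms of $p$. Choose $w_1,w_2,w_3$ among the $z_i$ so that their values at $0$ generate $\kappa_{\alpha_0}$ over $\kappa^p$. Then $L'=\bigoplus L^pw^I$, regular elements have regular coordinates, and $\cO'=L'\cap\kappa[[t]]$ is a discrete valuation ring with residue field $\kappa_{\alpha_0}$.

Write $z_i=\sum w^Iz_{iI}^p$. The matrix $(z_{iI})$ is regular at $0$ and has rank $p^3$ there. Its column space $W\subset L^{m+1}$ consists of the vectors $(\mu(z_i))$, where $\mu\colon L'\to L$ is $p^{-1}$-linear. Hence
\[
W'=W\cap (L')^{m+1}
\]
contains $(\lambda_\alpha z_i)$.

We claim that $W'$ has dimension one over $L'$. A basis of the saturated module $W'\cap(\cO')^{m+1}$ reduces to independent vectors of $\kappa_{\alpha_0}^{m+1}$. These lie in the column space of $(z_{iI}(0))$. The claim follows because the $z_i(0)$ determine $\alpha_0$.

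Let $h$ be the absolute height over $\kappa(t)$, and put $h_0=\max h(z_i)$. Call an element \emph{small} if its height is at most $ch_0$, where $c$ depends only on $p$ and may grow during the argument. Call a subspace small if it has a basis with small entries. A bounded number of field operations preserves smallness, and so does taking a $p$th root.

The coordinate derivations $D=\partial_t,\partial_{u_l}$ also preserve smallness. Indeed, let $Q\in\kappa[t][Y]$ be the primitive minimal polynomial of $f$. Its degree in $t$ is $h(f)\deg_YQ$, and $Df=-(DQ)(f)/Q'(f)$.

On $L'$, the derivations $\partial/\partial w_i$ are obtained from three coordinate derivations by inverting a $3\times3$ Jacobian matrix. Use these formulae to extend them to $L$. The coordinates $f_I$ of $f=\sum w^If_I^p$ are $p$th roots of fixed polynomials in the $w_i$ and the derivatives of $f$. So they are small when $f$ is, and $W$ is small.

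The derivations of $L$ over $L'$ are spanned by the
\[
\widetilde D=D-\sum_i(Dw_i)\,\partial/\partial w_i ,
\]
with $D$ a coordinate derivation. If some $\widetilde D$ does not preserve $W$, replace $W$ by the kernel of the $L$-linear map $\widetilde D\colon W\to L^{m+1}/W$. This kernel is small, contains $W'$, and has smaller dimension. After at most $p^3$ steps we reach a subspace stable under every $\widetilde D$. Its reduced echelon basis has entries in $L'$, so it is the line $LW'$.

Since $\lambda_\alpha z_0=1$, the elements $\lambda_\alpha z_i$ are therefore small, and so are the $\lambda_\alpha(w^I)$. It follows that $\lambda_\alpha$ sends small elements of $L'$ to small elements. Applying this six times to $z_i^{p^j}$ gives
\[
Nh_0\le ch_0,
\]
with $c$ independent of $n$. For large $n$ we conclude that $h_0=0$, that is, $z_i\in\kappa$.

The vector $(\lambda_{\alpha_0}z_i)$ now lies in $W'$ as well, so $\lambda_\alpha=\lambda_{\alpha_0}$ on $L'$. Write $\alpha=g\alpha_0$, where $g\in L'$ because $\alpha$ is closed. We obtain $\lambda_{\alpha_0}((g-g^p)f)=0$ for all $f\in L'$. Thus $g=g^p$, and $g=g(0)=1$. This proves the first part.

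For the second part, take the $w_i$ in $\kappa$. The same estimates give $Nh(\epsilon)=h(\lambda_{\alpha_0}^6\epsilon)\le ch(\epsilon)$. So $\epsilon$ is algebraic over $\kappa$. Being separable, it lies in $\kappa$.
\end{proof}

We fix such an $n$ from now on, and put $q=p^n$.

\section{An auxiliary curve}
\label{curve}

Let $H$ be the one-dimensional formal group over $\mathbb Z_p$ with logarithm $\sum_{i\ge0}T^{q^i}/p^i$. It has height $n$. Let $H^\vee$ be the dual $p$-divisible group, which is a formal group of dimension $n-1$.

\begin{lemma}
\label{existence}
There are an algebraically closed field $k$ of characteristic $p$ and a smooth projective curve $\cX$ over the Witt ring $W(k)$ such that the formal group of its Jacobian $J$ is an extension
\[
0\to\widehat{\mathbb G}_m^{\,f}\to\widehat J\to H\times H^\vee\to0 .
\]
\end{lemma}

\begin{proof}
As in \cite{PU}, we start from the curve $X_1$ over $\overline{\mathbb F}_p$ given by $y^{q-1}=x(1-x)$. Each character $a\ne0,(q-1)/2$ of $\mu_{q-1}$ occurs once in its first cohomology. The regular differentials are the $y^a\,dx/(x(1-x))$ with $0<a<(q-1)/2$.

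Exactly one of the $n$ characters $(p-1)p^i$, $0\le i<n$, exceeds $(q-1)/2$. This Frobenius orbit and its negative therefore cut out two mutually dual summands of the $p$-divisible group of the Jacobian, of height $n$ and dimensions $1$ and $n-1$. Each has an action of $W(\mathbb F_q)$ and so is isoclinic. The polarised $p$-divisible group thus splits as
\[
(H\times H^\vee)_{\overline{\mathbb F}_p}\times Y_0 .
\]

Identify finitely many disjoint pairs of points $(x_e,y_e)$ of $X_1$ to obtain a nodal curve $X_2$. Over its universal deformation, the formal completion of $\Pic^0$ is an extension of a principally polarised formal abelian scheme $\mathcal A$ by a torus \cite[Chapter II]{FC}. This gives a map
\[
\psi\colon\Def(X_2)\to\Def(\mathcal A_0)
\]
of formally smooth spaces over $W(\overline{\mathbb F}_p)$, where $\mathcal A_0$ is the polarised Jacobian of $X_1$.

The tangent space of the target consists of the symmetric tensors in $H^1(X_1,\cO)^{\otimes2}$. Let $v(x)\in H^1(X_1,\cO)$ be evaluation of differentials at $x$ in a local coordinate. The Schiffer variation of $X_1$ at $x$ has image $\pm v(x)\otimes v(x)$. The first order smoothing of the node $e$ has image
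\[
\pm\bigl(v(x_e)\otimes v(y_e)+v(y_e)\otimes v(x_e)\bigr).
\]
Over $\mathbb C$ this is the Fay--Yamada formula \cite{Ya}. It holds in every characteristic, because both sides are sections of a vector bundle on the stack of curves with two points and jets of coordinates, and this stack is smooth over $\mathbb Z$.

The $v(x)$ span $H^1(X_1,\cO)$. With enough general pairs, $\psi$ is therefore smooth, and it remains smooth on the divisor where any one node persists.

By Serre--Tate theory, the deformations whose $p$-divisible group has the form $(H\times H^\vee)\times Y$ make up a smooth subspace of $\Def(\mathcal A_0)$, namely the polarised deformation space of $Y_0$. Let $R$ be the ring of its inverse image under $\psi$. It is a power series ring over $W(\overline{\mathbb F}_p)$. At the generic point of $R/p$ no node persists, and $Y$ is ordinary there, since the generic deformation of a principally quasi-polarised $p$-divisible group is ordinary \cite{NO}.

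Let $k$ be an algebraic closure of the fraction field of $R/p$. Lift $R\to k$ to $R\to W(k)$, using a Frobenius lift on $R$, and let $\cX$ be the resulting curve. The finite part of $\Pic^0[p^\infty]$ over $R$ is an extension of $\mathcal A[p^\infty]$ by a multiplicative group. Over $W(k)$ it becomes a $p$-divisible subgroup of $J[p^\infty]$ of full dimension. Its connected part is therefore $\widehat J$, and this has the stated form.
\end{proof}

Fix $k$ and $\cX$, with special fibre $X$. Let $\Lambda$ be the completed algebraic closure of $W(k)[1/p]$, with valuation ring $\cO$ and maximal ideal $\mm$. Choose $\pi,\varpi\in\cO$ with
\[
\pi^p=p,\qquad \varpi^{q-1}=-p .
\]
Note that $\cO/p$ is a $k$-algebra, and that $\cX_{\cO/p}$ is the base change of $X$.

Over $k$ we have $J[p]=\mu_p^f\times H[p]\times H^\vee[p]\times(\mathbb Z/p)^f$. Accordingly $H^1(X,\cO)$ has a basis
\begin{equation}
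\label{basis}
\xi_0,\ \Phi\xi_0,\ \dots,\ \Phi^{n-2}\xi_0;\qquad \xi';\qquad \xi_1,\dots,\xi_f,
\end{equation}
belonging to the last three factors. Here $\Phi\xi'=0$, and $\Phi\xi_i=\xi_i$ for $i\geq1$. The first group is a single nilpotent chain because $\Hom(H[p],\alpha_p)$ has dimension one. The map $\phi_{\xi_0}\colon H[p]\to\alpha_{p^{n-1}}$ is onto, with kernel of order $p$. So we may scale $\xi_0$ to have
\[
\phi_{\xi_0}=T^p+\text{higher terms}.
\]

\section{The spectrum of a bundle}
\label{spectrum}

A \emph{Gauss field} $K$ is the strict henselisation of some $\Lambda(u_1,\dots,u_s)$ for the Gauss valuation. Its residue field $\kappa$ is standard. Its value group is divisible, so its absolute Galois group is pro-$p$ and (G2) applies. Since $K^*=\Lambda^*\cO_K^*$, there are maps
\[
\dlog\colon K^M_i(K)/p\to\Omega^i_{\cO_K/\cO}/p .
\]

A \emph{marked curve} is a projective nodal curve $\cD$ over $\cO$, with smooth generic fibre $D$ and special fibre of compact type, together with a closed immersion $\cX_{\cO/p^2}\to\cD_{\cO/p^2}$.

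Let $E$ be a $G$-bundle on $D_K$. Let $F$ be the strict henselisation of $K(D)$ at the generic point of $X_\kappa$. It is a Gauss field, with one further coordinate $x$ lifting a separating element of $k(X)$. By \eqref{kunneth},
\[
\rho:=\dlog r(E_F)=\dlog A+\sum_\eta\dlog B_\eta\wedge\dlog f_\eta .
\]
The sum is an element of $(\Omega^2_{\cO_K/\cO}/p)\otimes_kH^0(X,\Omega^1)$. Its pairing with $\xi\in H^1(X,\cO)$ is
\begin{equation}
\label{bxi}
b(\xi)=\sum_\eta\phi_\xi(\eta)\dlog B_\eta ,
\end{equation}
where $\eta$ is extended to $\cD$ and then restricted to $\cX_{\cO/p}$. Both $\dlog A$ and $b$ are determined by $\rho$.

Let $\alpha$ be the reduction of $\dlog A$ modulo $\mm$. We call $E$ \emph{good} if $\alpha\ne0$ and $b(\xi_i)\equiv0\bmod\mm$ for $1\le i\le f$. By (G2), $\alpha$ is then a symbol form.

We choose the basis in \eqref{kunneth} as follows. The first vectors $\eta_1,\dots,\eta_f$ map to the basis of $J[p](k)$ dual to $\xi_1,\dots,\xi_f$. The others map to zero in $J[p](k)$, and $\sum'$ will denote a sum over these. In particular $b(\xi_i)=\dlog B_{\eta_i}$.

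Each of the remaining $\eta$ gives a point $T$ of $H[p](\cO/p^2)$. Up to a unit, $[p](T)$ is a product of $q$ linear factors whose roots, divided by $\varpi$, reduce to the elements of $\mathbb F_q$. As $|p^2|<|\varpi|^q$, the element $T/\varpi$ is integral and reduces into $\mathbb F_q$. Hence
\begin{equation}
\label{leading}
\phi_{\xi_0}(\eta)=\varpi^pc_\eta,\qquad c_\eta\in\cO,\quad\bar c_\eta\in\mathbb F_q .
\end{equation}
For $i\in\mathbb Z/n$ we put
\[
\beta_i={\sum}'\,\bar c_\eta^{\,p^i}\,\overline{\dlog B_\eta}.
\]
These are closed forms over $\kappa$, and $\Car\beta_{i+1}=\beta_i$.

The next theorem is where we use that the Rost invariant over $F$ is a single symbol.

\begin{theorem}
\label{special}
Let $E$ be good. Then $b(\xi_i)\equiv0\bmod\pi$ for $1\le i\le f$, and $\beta_0$ is the reduction of $b(\xi_0)/\varpi^p$. The spectrum $\Sigma(E)$ of $(\alpha,\beta_0)$ is defined, and all its elements are special for $\alpha$.
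\end{theorem}

\begin{proof}
We work modulo $\pi$. Write $A=\{a_1,a_2,a_3\}$ with the $a_i$ units. Since $\alpha\neq0$, we can complete the $a_i$ by elements $v_l$ to \'etale coordinates on $\cO_K$.

By (G2), $\rho=\dlog g_1\wedge\dlog g_2\wedge\dlog g_3$ for units $g_i$ of $\cO_F$. The span of the $\dlog g_i$ has a basis whose members are the $\dlog a_i$ plus terms in the $dv_l$ and $dx$. The part of $\rho$ not involving $dx$ is $\dlog A$, so the terms in the $dv_l$ vanish. Thus
\[
\rho=\bigwedge_{i=1}^3(\dlog a_i+e_i\,dx)=\dlog A+\iota_\delta(\dlog A)\wedge dx,
\qquad\delta=\sum_i e_ia_i\partial_{a_i}.
\]
Let $\omega_l=w_l\,dx$ be a basis of $H^0(X,\Omega^1)$. Then $\delta=\sum w_l\delta_l$, where the $\delta_l$ are derivations of $\cO_K/\pi$ in the span of the $\partial_{a_i}$. Put $\delta(\xi)=\sum\langle\omega_l,\xi\rangle\delta_l$, so that
\[
b(\xi)=\iota_{\delta(\xi)}\dlog A .
\]

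The derivation $\partial_x-\delta$ kills the $g_i$, and hence so does its $p$th power. That power also kills $x$ and the $v_l$. Therefore
\begin{equation}
\label{pcurv}
(\partial_x-\delta)^p=0 .
\end{equation}

Let $\bb$ be the restricted Lie algebra over $k$ generated by the $\delta_l$. Let $\bb_s$ be the span of the $p^i$th powers of brackets of $j$ generators, for $jp^i\ge s$. By Jacobson's formula, modulo the restricted ideal generated by $[\bb,\bb]$, tensored with $k(X)$, equation \eqref{pcurv} reads
\[
\sum_l w_l^p\,\delta_l^p+\sum_l(\partial_x^{p-1}w_l)\,\delta_l\equiv0 .
\]
Now $\partial_x^{p-1}w_l=-(\Car\omega_l/dx)^p$, and the $w_l^p$ are linearly independent over $k$. Comparing coefficients gives $\delta(\Phi\xi)\equiv\delta(\xi)^p$ modulo that ideal. In particular $\delta(\Phi\xi)\in\bb_2$ for every $\xi$.

Since $\phi_{\xi'}^p=0$, the values of $\phi_{\xi'}$ in $\cO/p$ are divisible by $\pi$, and so $\delta(\xi')=0$. By \eqref{basis}, the space $\bb/\bb_2$ is then spanned by $\delta(\xi_0)$. Let $\mathfrak a$ be the restricted subalgebra generated by this one element. It follows that $\bb_s\subset\mathfrak a+\bb_{s+1}$ for all $s$.

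All the $\delta(\xi)$ vanish modulo $\mm$. For $\xi_1,\dots,\xi_f$ this is the hypothesis, and for the other basis vectors $\phi_\xi$ is nilpotent. Hence $\bb_s=0$ for large $s$. So $\bb=\mathfrak a$ is commutative, and we have the exact relation
\[
\delta(\Phi\xi)=\delta(\xi)^p .
\]
For $i\ge1$ this gives $\delta(\xi_i)=\delta(\xi_i)^p=\delta(\xi_i)^{p^2}=\dots=0$, which is the first assertion.

By \eqref{bxi} and \eqref{leading} we now have
\[
b(\Phi^i\xi_0)\equiv\varpi^{p^{i+1}}{\sum}'c_\eta^{p^i}\dlog B_\eta\pmod\pi .
\]
In particular $\delta(\xi_0)=\varpi^p\tilde\theta$ for a derivation $\tilde\theta$ in the span of the $\partial_{a_i}$. Let $\theta$ be its reduction modulo $\mm$. For $i\le n-3$ we have $p^{i+1}/(q-1)<1/p$, so we may divide by $\varpi^{p^{i+1}}$ and reduce. This gives
\[
\iota_{\theta^{p^i}}\alpha=\beta_i\qquad(0\le i\le n-3).
\]
The case $i=0$ shows that the spectrum is defined, and that $\theta$ induces the derivation of $\kappa_\alpha$ used to define it.

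Suppose that $\theta^{p^3}u=\epsilon u$, with $0\neq u\in\kappa_\alpha$ and $\epsilon\in\kappa^p$. Then
\[
\dlog u\wedge\beta_3=\epsilon\alpha,\qquad \dlog u\wedge\beta_{n-3}=\epsilon^N\alpha .
\]
Every form $\dlog u\wedge\beta_i$ is closed, and six applications of $\Car$ carry the first of the displayed forms to the second. So $\epsilon$ is special.
\end{proof}

We need one bundle whose spectrum is not constant.

\begin{lemma}
\label{example}
There is a good bundle $E$ on the marked curve $\cX_\cO$ with $\Sigma(E)\not\subset k$.
\end{lemma}

\begin{proof}
Let $K_1$ be the Gauss field with the single coordinate $a_1$, and let $L=K_1(a_1^{1/p})$. The Galois group of $L/K_1$ acts trivially on $\cO_L/\pi$. We first work in the completions of these fields.

Put $T=\varpi(y+a_1^{1/p})$ with $y$ integral. From the logarithm of $H$ we find
\[
\frac{1}{p\varpi}\operatorname{Tr}_{L/K_1}\log_HT\equiv y-y^q-a_1^{q/p}\pmod\mm .
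\]
By Hensel's lemma we can choose $y$ so that the left side is zero. The trace of $T$ in the group $H$ is then a torsion point. It is congruent to $[p](T)$, and hence to $0$, modulo $\pi$. Non-zero torsion points have absolute value at least $|\varpi|$, so this trace is zero.

Lift the point $(T,0)$ of $H\times H^\vee$ to $\widehat J$. The trace of the lift lies in $\widehat{\mathbb G}_m^{\,f}$. By Tsen's theorem the Brauer group of $K_1$ vanishes, and so does that of its completion. The trace is therefore a norm, necessarily from principal units. Correcting the lift, we obtain a point of trace zero. The points of trace zero form a smooth variety over the henselian field $K_1$, so we may replace this one by a point $P\in J(L)$ of trace zero congruent to it modulo $p$.

The point $P$ is a line bundle on $\cX_{\cO_L}$ with trivial norm, and so gives a torsor under the norm one torus. Its generic class is the norm $g$ of a local generator. Modulo $\pi$ the norm is the $p$th power. So $P$ becomes a point of $J[p]$, and the relative form $\dlog g$ is the differential attached to it in section \ref{terms}.

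Let $K\supset K_1$ be the Gauss field with coordinates $a_1,a_2,a_3$. The construction preceding (G3) gives a bundle $E$ on $\cX_K$ with Rost invariant $\{a_1,a_2,a_3g^e\}$. Since $g$ is defined over $K_1$, we have $\alpha=\bigwedge\dlog a_i$ and
\[
b(\xi)\equiv e\,\phi_\xi(P)\dlog a_1\wedge\dlog a_2\pmod\pi .
\]
As $P$ lies in the formal group, $E$ is good. Moreover $\theta=e(\bar y^p+a_1)\,a_3\partial_{a_3}$. So $\Sigma(E)$ contains $e(\bar y^p+a_1)^{p^3}$, which is not in $k$.
\end{proof}

\section{Moduli spaces of principal bundles}
\label{moduli}

Consider all good bundles, on all marked curves and over all Gauss fields, whose spectrum is not contained in $k$. They exist by lemma \ref{example}. Let $\nu\le p^3$ be the largest cardinality of such a spectrum. Let $j$ be the least level of an element outside $k$ in a spectrum of cardinality $\nu$.

\begin{lemma}
\label{glue}
For every sufficiently large $g$ there are a curve $\cD$ of genus $g$ with $m\le2p^3$ markings, a Gauss field $K$, and a bundle $E$ on $D_K$ with the following properties.
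\begin{enumerate}
\item The moduli point of $D$ lies over the generic point of $M_{g,\mathbb Q}$.
\item The bundle $E$ is good for every marking.
\item The spectrum $\Sigma_i$ for the $i$th marking has $\nu$ elements, one of which is $z_i^{p^j}$, where $z_1,\dots,z_m$ determine $\alpha$.
\end{enumerate}
Once $\cD$ is chosen, $E$ may be taken in any given dense open substack of $\Bun_G(D)$.
\end{lemma}

\begin{proof}
Take a marked curve $\cD_0$ and a bundle $E_0$ over a Gauss field $K_0$ attaining $\nu$ and $j$. Let $z^{p^j}$ be an element of level $j$ in its spectrum. Choose a section $x_0$ of the smooth locus of $\cD_0$. By (G2), the fibre of $E_0$ at $x_0$ is $\tau=[a_1,a_2,a_3]$ with the $a_i$ units. As $\alpha\ne0$, we can extend the $a_i$ to coordinates $a_1,a_2,a_3,u_1,\dots,u_s$ of $K_0$.

Lemma \ref{determine} applies to $z$ and provides $\gamma_1,\dots,\gamma_m$. Put $z_i=\gamma_iz$. The generators of $\Gamma$ lift, by the same formulae, to automorphisms of the strict henselisation of $\Lambda(a_1,a_2,a_3,u_1,u_2,\dots)$. These lifts preserve the class of $\tau$. Indeed, constants are $p$th powers, while $a_i$ and $1-u_1^pa_1$ are norms of the kind allowed in (G3).

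The bundles $\gamma_iE_0$ are all defined over one Gauss field $K$, obtained by using finitely many of the $u_l$, and the $z_i$ determine $\alpha$ over its residue field. The bundle $\gamma_iE_0$ is good, has spectrum $\gamma_i\Sigma(E_0)$, and has fibre isomorphic to $\tau$ at $x_0$.

Attach $m$ copies of $\cD_0$, each along $x_0$, to disjoint sections of a smooth projective curve over $\cO$ of any genus. Put $\gamma_iE_0$ on the $i$th copy and the constant bundle $\tau$ on the central curve, and glue. For every large $g$ we obtain a nodal curve of genus $g$ and of compact type, with a bundle over $K$. It remains to smooth it.

Let $\mathcal Y\to S$ be a smooth chart of the stack of nodal curves over $\mathbb Z$, with $y_0\in S(\cO)$ giving our curve. Let $U$ be a smooth chart of the relative stack of $G$-bundles over $S_\Lambda$, with $v_0\in U(K)$ giving our bundle. Then $U\to S_\Lambda$ is smooth. Since $K$ is henselian, every $y\in S(\cO)$ close to $y_0$ lifts to some $v\in U(K)$ close to $v_0$.

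As $\Lambda$ has infinite transcendence degree, we can take $y$ generic over $\mathbb Q$. A $K$-point of the smooth fibre $U_y$ can be approximated by $K$-points of any dense open subset, which gives the last assertion. If $y\equiv y_0\bmod p^2$, the curve $\cD=\mathcal Y_y$ inherits the $m$ markings.

Finally, let $F$ be the field attached to one of the markings over $y_0$, and extend its coordinate $x$ to a relative \'etale coordinate on $\mathcal Y$. The tautological $\cO_F$-point of $\mathcal Y$ moves to a nearby point over $y$ with the same value of $x$. This identifies $F$ with the corresponding field for $\cD$, compatibly with the marking. Together with $v$, it gives an $F$-point of $\mathcal Y\times_SU$ close to the original one.

Over a henselian field, the isomorphism class of the fibre of a $G$-torsor is locally constant on rational points. So $\rho$ is unchanged when $(y,v)$ is close enough to $(y_0,v_0)$. Hence $\alpha$, goodness and the spectra are unchanged too.
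\end{proof}

\begin{theorem}
\label{nocurve}
Let $E$ be as in lemma \ref{glue}. No family of $G$-bundles on $D$, parametrised by an open subset of $\mathbb P^1_K$ containing $0$ and $\infty$, has fibre $E$ at $0$ and a fibre defined over $\Lambda$ at $\infty$.
\end{theorem}

\begin{proof}
Suppose that there is such a family, and let $s$ be the coordinate on $\mathbb P^1$. Write $\alpha_0$ for the form $\alpha$ of $E$. For $r=|s_0|$ with $s_0\in\Lambda^*$, let $K_r\supset K(s)$ be the Gauss field with the additional coordinate $s/s_0$, whose residue class we call $t$. The family gives a bundle $E_r$ over $K_r$, with form $\alpha_r$.

Over $K(D)(s)$, the Rost invariant of the family differs from that of $E$ by a class which is unramified and zero at $s=0$. Such a class is a sum of symbols, each having an entry equal to $1$ at $s=0$. For small $r$ these entries are congruent to $1$ modulo $p$. So $E_r$ has the same forms $\rho$ as $E$, and the following statement holds:
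\begin{itemize}
\item[$(*_r)$] $\alpha_r=\alpha_0$, and for each $i$ the bundle $E_r$ is good for the $i$th marking, with spectrum $\Sigma_i$.
\end{itemize}
The same argument at $s=\infty$ shows that $\alpha_r=0$ for large $r$. We shall reach a contradiction by proving $(*_r)$ for all $r$.

For each marking, write the classes $A$ and $B_\eta$ over $K(s)$ as sums of symbols and apply $\dlog$. We get finitely many forms. Their coefficients, in terms of $ds/s$ and the differentials of the coordinates of $K$, are rational functions $\varphi\in K(s)$ with $|\varphi|_r\le1$ for all $r$.

Factoring into linear factors over $\overline K$ shows how such a function behaves. The norm $|\varphi|_r$ is continuous in $r$. Apart from finitely many \emph{critical} radii, all in $|\Lambda^*|$, the reduction $\bar\varphi_r$ lies in $\kappa$, and it is constant on each of the remaining intervals. At a critical radius $\bar\varphi_r\in\kappa(t)$ is regular at $0$ and $\infty$. Its value at $0$ is the constant on the interval below, and its value at $\infty$ is the constant on the interval above.

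Thus $(*_r)$ holds on the whole of an interval between critical radii or nowhere on it. Suppose that it holds on the interval below a critical radius $r$. Then $\alpha_r$ specialises to $\alpha_0$ at $t=0$, and so is non-zero. By theorem \ref{special}, the forms representing $b(\xi_1),\dots,b(\xi_f)$ have norm at most $|\pi|$ on that interval. By continuity the same is true at $r$. So $E_r$ is good for every marking.

By lemma \ref{specialise}, the characteristic polynomial of $\theta^{p^3}$ for the $i$th marking specialises at $t=0$ to a polynomial whose set of roots is $\Sigma_i$. The $i$th spectrum of $E_r$ therefore has at least $\nu$ elements and is not contained in $k$. By the choice of $\nu$ it has exactly $\nu$ elements.

These elements are separable over $\kappa(t)$ and have distinct specialisations. By Hensel's lemma they lie in $\kappa[[t]]$. Let $\epsilon_i(t)$ be the one with value $z_i^{p^j}$ at $0$. By the choice of $j$, it is a $p^j$th power in the separable closure of $\kappa(t)$, and hence in $\kappa(t)(\epsilon_i)$. Thus
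\[
\epsilon_i(t)=z_i(t)^{p^j},\qquad z_i(t)\in\kappa[[t]],\qquad z_i(0)=z_i,
\]
and $z_i(t)$ has degree at most $p^3$ over $\kappa(t)$.

The $\epsilon_i(t)$ are special for $\alpha_r$ by theorem \ref{special}. The first part of theorem \ref{rigid} gives $\alpha_r=\alpha_0$. The second part then shows that every element of every spectrum of $E_r$ lies in $\kappa$. This proves $(*_r)$.

Now pass to $t=\infty$. On the interval above $r$ the form $\alpha$ is again $\alpha_0$, and the reductions of the $b(\xi_l)$, $l\geq 1$, again vanish. The spectra there are the $\Sigma_i$, by lemma \ref{specialise}. Induction over the finitely many critical radii completes the proof.
\end{proof}

The main result follows.

\begin{theorem}
Let $G$ be $G_2$, $F_4$ or $E_8$. There is an integer $g_0$ such that, for a very general complex curve $D$ of any genus $g\ge g_0$, the moduli space $M_G(D)$ is not retract rational. In particular it is not stably rational. The same holds for every component of the moduli space of bundles under any connected semisimple group having $G$ as a simple factor.
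\end{theorem}

\begin{proof}
First let $D$ be the curve over $\Lambda$ given by lemma \ref{glue}. Suppose that $M_G(D)$ is retract rational. We may choose the open set $M^\circ$ of the definition inside $\Bun_G(D)$, and then choose $E\in M^\circ(K)$. There is a rational map $\mathbb P^1_K\dashrightarrow M^\circ$ joining $E$ to a $\Lambda$-point. This contradicts theorem \ref{nocurve}.

Both this curve and a very general complex curve are base changes of the geometric generic curve of genus $g$ over $\mathbb Q$. So the conclusion holds for the complex curve as well.

For the last statement, $G$ is both simply connected and adjoint, so it is a direct factor of the larger group. Every component of the larger moduli space then has $M_G(D)$ as a direct factor.
\end{proof}

\end{document}
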